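# Reflection Positivity and Gapped Boundaries in Arbitrary Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which anomalies can be carried by a reflection positive topological field theory, for every compact fermionic symmetry group and every spacetime dimension $n\ge 4$. An invertible $(n+1)$-dimensional theory of finite order has a topological boundary with a unique vacuum if and only if its partition function is trivial on all manifolds whose background fields, away from a graph, are pulled back from a graph. If several vacua are allowed, the same holds with points in place of graphs. In both cases the boundary can be chosen to be a finite gauge theory. For connected symmetry groups it follows that Witten's global anomalies on homotopy spheres are the only obstruction to matching a torsion anomaly. In dimension four we also solve the problem with unbroken one-form symmetries. The proofs combine reflection positivity with surgery theory and profinite approximation.

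## 1 Introduction

Reflection positive topological field theories are expected to describe gapped quantum systems at low energy. The invertible ones are understood in every dimension: Freed and Hopkins [FH21] identify them with characters of bordism groups. Müller and Stehouwer [MS23] describe the symmetries entering this classification by fermionic groups. They classify the non-invertible theories with reflection structure and spin-statistics in dimensions one and two, and ask how the picture continues in higher dimensions.

From dimension three on there is a new phenomenon. A theory with a unique vacuum can be *anomalous*, meaning that it lives on the boundary of a non-trivial invertible theory. Some invertible theories have such a boundary, while others force every symmetric boundary to be gapless. This paper decides between the two cases for all symmetry groups when the boundary has dimension at least four. We begin by recalling what is known and stating the answer.

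### 1.1 Gapped boundaries and anomalies

That a symmetry protected phase can have a gapped symmetric surface with topological order was observed in [VS13]. Since then the problem has been approached from two sides.

On the constructive side, one enlarges the symmetry until the anomaly vanishes and then gauges the added part. This works for anomalies in the cohomology of a finite group [WWW18, Tac20, MSz20] and for further families of bordism invariants [KOT19].

On the side of obstructions, Wang and Senthil [WS14] found phases with no gapped symmetric surface. It was argued in [GHOTY17] that topological degrees of freedom cannot cancel a global anomaly associated with $\pi_n(G)$. Córdova and Ohmori [CO19, CO20] used reflection positivity to obtain obstructions from mapping tori such as $S^1\times K3$.

For finite groups in dimension four, the two sides have been brought together by physical and categorical methods [CWY24, DY25, DYY25]. Boundaries of three-dimensional theories are studied in [FT21]. We are not aware of an earlier necessary and sufficient criterion for Lie groups or for general dimensions.

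### 1.2 Main results

A compact fermionic group $G$ determines a stable tangential structure $B\to BO$, with bordism groups $\Omega_*^B$. We also allow higher-form symmetries; see Definition 2.1. Up to an Euler counterterm, a reflection positive invertible topological theory in dimension $n+1$ is a character
$$\alpha\colon \Omega^B_{n+1}\longrightarrow U(1).$$
Its deformation class is its restriction to the torsion subgroup [FH21, Yon19]. We call such a deformation class an *anomaly* in dimension $n$.

A *boundary theory* for $\alpha$ is a non-zero reflection positive extension of $\alpha$ to manifolds with boundary. It is *simple* if the state space of a disk is one-dimensional, which in particular rules out spontaneous breaking of $G$. We say that it *matches* the deformation class of $\alpha$.

The answer involves two classes of test manifolds.

**Definition 1.1.** Let $W$ be a closed $B$-manifold with structure map $f\colon W\to B$.

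- $W$ is *almost framed* if $f$ is null-homotopic on the complement of a finite set.
- $W$ is *graph-like* if, on the complement of an embedded finite graph, $f$ factors up to homotopy through a one-dimensional complex.

A homotopy sphere with any bundle is almost framed. The manifold $S^1\times K3$ with holonomy along the circle is graph-like. In general one can think of a graph-like manifold as a network of worldlines of gauge and gravitational instantons.

**Theorem 1.2 (Theorem 5.2).** *Let $n\ge4$ and let $\alpha$ have finite order. The following are equivalent.*

1. *$\alpha$ has a simple boundary theory.*
2. *$\alpha(W)=1$ for every graph-like manifold $W$.*
3. *$\alpha$ has a simple boundary theory which is a finite gauge theory.*

*The same holds if "simple" is omitted and "graph-like" is replaced by "almost framed".*

The implication from 1 to 2 holds for characters of any order. As a result we obtain a complete criterion for anomalies: one tests them on the graph-like, or almost framed, manifolds of finite order (Corollary 5.3). Section 6 makes the criterion explicit, with the following consequences.

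- For connected symmetry groups, an anomaly is matched by a simple theory exactly when it is trivial on homotopy spheres of finite order. So the global anomalies of [Wit82, Wit85] are the only obstruction. This produces a topological theory cancelling the eight-dimensional $Sp(N)$ anomaly, as proposed in [GHOTY17].
- For finite groups without time reversal, the obstructions form a short list depending on $n$ modulo $8$. The list is empty for $n\equiv 3,5,6,7$.
- The basic time reversal invariant topological superconductor in spacetime dimension $12,20,28,\dots$ has no boundary theory at all. This differs from what is expected in spacetime dimension $4$.

In Theorem 1.2 higher-form symmetries may be spontaneously broken. For $n=4$ we can also prescribe which one-form symmetries stay unbroken. Theorem 5.4 gives the necessary and sufficient condition, which extends the obstruction of [CO19].

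### 1.3 General structure of the proof

The proof has four steps.

- We show that graph-like manifolds are those whose structure lifts to a space $T$ which fibres over a graph with $(n-1)$-connected fibre (Section 3).
- We prove that boundary theories take positive values on certain highly connected manifolds. Cutting a graph-like manifold into such pieces gives the obstruction (Section 4).
- We approximate $T\to B$ by fibrations $B'\to B$ whose fibres have finite homotopy groups. A character of finite order which vanishes on $T$-manifolds already vanishes on $B'$-manifolds for some $B'$ (Appendix A).
- We sum over $B'$-structures on the boundary and check reflection positivity (Section 5).

For even $n$, the second step follows the use of stable diffeomorphism in [FKNSWW05, CO20, RSP22]. For $n\equiv3 \bmod 4$ it needs an arithmetic argument about quadratic forms. That argument is related to the theorem of [GRW26] that topological field theories do not detect the Milnor sphere; here we have to keep track of the bounding manifold as well. The last step is a boundary version of the finite path integral [Qui95, FHLT10] and of symmetry extension [WWW18].

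### 1.4 Outlook

**Dimension three.** For $n=3$ our criterion is complete for bosonic groups and for groups without time reversal (Proposition 6.7). We do not treat the fermionic time reversal anomalies with $\alpha(K3)=-1$. These are expected to require the non-abelian surface theory of [FCV13].

**Characters of infinite order.** We expect that a character with a boundary theory always has finite order, but we do not prove this. The question does not affect the classification of anomalies. It is empty when $n$ is even and $G$ is a compact Lie group, because then $\Omega^B_{n+1}$ is finite.

**Extended theories.** We work with non-extended functors, so the obstructions hold under weak assumptions. It would be interesting to equip our gauge theories with an extended positivity structure of the kind proposed in [MS23, Wes26].

**Conventions.** Manifolds are smooth and compact, and corners are smoothed without comment. The boundary has dimension $n\ge3$ and the bulk has dimension $n+1$. We write $I=[0,1]$, $\natural$ for boundary connected sum and $Y\langle k\rangle$ for the $(k-1)$-connected cover of $Y$. A space is *$\pi$-finite* if it has finitely many components, each with finitely many non-zero homotopy groups, all finite. The category $\mathsf{sHilb}$ consists of finite-dimensional $\mathbb Z_2$-graded Hilbert spaces and even maps, with the Koszul braiding.

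## 2 Boundary theories

In this section we define boundary theories and derive the rules used to compute with them.

### 2.1 Symmetry types

A fermionic group is a Lie group $G$ with a grading $\theta\colon G\to\mathbb Z_2$ and an even central element $c$ of square one [MS23, Section 3]. Suppose $c\ne1$, and let $\omega$ be the class of the extension $G\to G_b=G/\langle c\rangle$. The associated tangential structure consists of a map to $BG_b$ together with identifications $w_1=\theta$ and $w_2=\omega+\theta^2$. For $c=1$ only the first identification is imposed. Both cases are instances of the following definition.

**Definition 2.1.** A *symmetry type* is a homotopy pullback
$$\xi\colon B=X\times_{\tau_{\le k}BO}BO\longrightarrow BO,\qquad k\in\{1,2\},$$
where $X$ is a connected CW complex with finite fundamental group and finitely generated homotopy groups.

Fix a symmetry type and put $\pi=\pi_1B$. The space $B$ is connected and of finite type, and $\pi$ is finite. A *$B$-structure* on $W$ is a map $f\colon W\to B$ with a stable isomorphism $TW\cong f^*\xi$. We write $MB$ for the Thom spectrum of $-\xi$, so that $\Omega_*^B=\pi_*MB$. The same notation is used for any space over $B$.

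Whitney sum gives an action of $B\mathrm{Spin}$ on $B$, which makes $MB$ an $M\mathrm{Spin}$-module. After fixing a $B$-structure on a point, every spin manifold is a $B$-manifold.

**Remark 2.2.** If the structure map of $W$ is null-homotopic, then the $B$-structure comes from a stable framing, and hence from a spin structure. If $W$ is also simply connected, the $B$-structure is therefore determined by an orientation. In particular all $B$-structures on a disk of positive dimension are isomorphic.

### 2.2 The definition

The category $\mathsf{Bord}^{B,\partial}_{n+1}$ has as objects the $n$-dimensional $B$-manifolds, possibly with boundary. A morphism $V_0\to V_1$ is an $(n+1)$-dimensional $B$-manifold $W$ with corners, up to isomorphism relative to $V_0$ and $V_1$. Its boundary consists of $V_0$, $V_1$ and a bordism $\partial_fW$ from $\partial V_0$ to $\partial V_1$, called the *free boundary*. An $(n+1)$-manifold with no specified ends is regarded as a morphism $\emptyset\to\emptyset$ whose whole boundary is free.

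This is a rigid symmetric monoidal dagger category in the usual way; compare [FH21, Section 4], [Ste24] and [Mül26]. The morphism $W^\dagger$ is the same manifold with the same map to $B$, with the ends exchanged and the stable isomorphism reflected. When there are no ends we also write $\overline W$. The cylinder $W\times I$ provides bordisms, relative to the ends, from $W^\dagger\circ W$ and from $W\circ W^\dagger$ to identities.

**Definition 2.3.** A *boundary theory* for a character $\alpha$ of $\Omega^B_{n+1}$ is a symmetric monoidal dagger functor
$$Z\colon\mathsf{Bord}^{B,\partial}_{n+1}\longrightarrow\mathsf{sHilb}$$
with the following properties.

- Closed $n$-manifolds have one-dimensional state spaces.
- $Z(W)=\alpha(W)$ for closed $(n+1)$-manifolds $W$.
- $Z(D^n)\neq0$.

It is *simple* if $\dim Z(D^n)=1$.

**Lemma 2.4.** *Let $Z$ be a boundary theory for $\alpha$.*

1. *If $\partial W=\partial W'$, then $Z(W)=\alpha(W\cup\overline{W'})\,Z(W')$. In particular $Z(W)$ is unchanged by surgeries in the interior over which the $B$-structure extends.*
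2. *We have $Z(V\times I)\ge0$ for every object $V$. The inequality is strict if $V$ embeds in the free boundary of a morphism on which $Z$ is non-zero. In particular $d:=Z(D^{n+1})>0$.*
3. *If $W=W'\cup C$, where $C$ is a bordism from $\partial W'$ to $\partial W$, then $Z(W\cup C^\dagger)=Z(W')$.*
4. *Suppose $Z$ is simple. Then attaching a $1$-handle to $W$ divides $Z(W)$ by $d$. So does removing an open tubular neighbourhood of a properly embedded arc.*

*Proof.* Let $b_V\colon\emptyset\to V$ be the manifold $V\times I$, with all of its boundary except $V\times\{1\}$ declared free.

(1) Put $N=\partial W$. Cutting off a collar gives $Z(W)=\langle Z(b_N),w\rangle$ and $Z(W')=\langle Z(b_N),w'\rangle$ for vectors $w,w'$ in the line $Z(N)$. They have norm one, since doubles are null-bordant. Hence $w=\langle w',w\rangle w'=\alpha(W\cup\overline{W'})w'$.

(2) We have $Z(V\times I)=\|Z(b_V)\|^2$. A morphism with $V$ in its free boundary factors through $\mathrm{id}\sqcup b_V$. For the last claim, embed $D^n$ in the free boundary of the identity morphism of $D^n$.

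(3) This follows from (1), because $C^\dagger\circ C$ is bordant to a cylinder relative to its ends.

(4) Let $D_1,D_2$ be the attaching disks and write $W=W^\circ\circ(b_{D_1}\sqcup b_{D_2})$. The manifold with the handle attached is $W^\circ\circ h$, where $h\colon\emptyset\to D_1\sqcup D_2$ is the handle. By simplicity $Z(h)=\lambda\, Z(b_{D_1})\otimes Z(b_{D_2})$ for a scalar $\lambda$. Since $(b_{D_1}\sqcup b_{D_2})^\dagger\circ h$ is a disk, we get $d=\lambda d^2$.

If $W'$ is obtained by removing an arc, then $W$ is $W'$ with an $n$-handle attached. The reverse of an $n$-handle is a $1$-handle, so the second claim follows from the first and (3). ∎

### 2.3 Boundary theories from partition functions

It will be enough to construct a partition function. The next lemma combines the universal construction [BHMV95] with the Doplicher–Roberts theorem, as in the reconstruction theorem of [MW26].

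**Lemma 2.5.** *Let $z$ be a complex function on the endomorphisms of $\emptyset$ which is multiplicative, with $z(\emptyset)=1$. Suppose that for every $V$ the kernel $z(W^\dagger\circ W')$ on morphisms $\emptyset\to V$ is positive semidefinite and of finite rank. Then $z$ is the partition function of a symmetric monoidal dagger functor $Z$ to $\mathsf{sHilb}$. If $r$ and $e$ are the coevaluation and evaluation of $V$, then*
$$(\dim Z(V))^2\le z(r^\dagger\circ r)\,z(e\circ e^\dagger).$$

*Proof.* Linearise the bordism category. Call $f$ negligible if $z(g\circ(f\sqcup\mathrm{id})\circ h)=0$ whenever the composite is an endomorphism of $\emptyset$. The negligible morphisms form a tensor ideal closed under $\dagger$. By rigidity, $f$ is negligible exactly when $(f\sqcup\mathrm{id})\circ r$ is a null vector of the kernel.

The quotient category therefore has finite-dimensional morphism spaces. It satisfies $\mathrm{End}(\emptyset)=\mathbb C$ by multiplicativity. Moreover $\sum f_i^\dagger f_i=0$ implies that every $f_i$ vanishes. Adding direct sums and images of projections yields a symmetric $C^*$-tensor category with conjugates and simple unit. Every such category has a symmetric monoidal dagger functor to $\mathsf{sHilb}$ [DR89, Müg07].

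The vectors $Z(r)$ and $Z(e^\dagger)$ have the Hilbert–Schmidt norms of two mutually inverse matrices. The inequality is then Cauchy–Schwarz. ∎

## 3 Graph-like manifolds

In this section we describe the test manifolds by tangential structures and collect the facts from surgery theory that we need.

### 3.1 A Whitehead tower over a graph

Choose a surjection $\Phi\to\pi$ from a finitely generated free group, and let $K=B\Phi$ be the corresponding wedge of circles. We construct fibrations $T_k\to K$ with fibre $B\langle k+1\rangle$, starting from $T_1=B\times_{B\pi}K$.

Given $T_{k-1}$, the fundamental class in $H^k(B\langle k\rangle;\pi_kB)$ is $\Phi$-invariant. Since $K$ is one-dimensional, it extends to a class in $H^k(T_{k-1};\pi_kB)$ with local coefficients. Let $T_k\to T_{k-1}$ be the fibration with fibre $K(\pi_kB,k-1)$ classified by this extension. We put
$$T=T_{n-1},\qquad \widetilde T=B\langle n\rangle.$$
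The fibre of $T\to B$ is connected, and its homotopy groups vanish above degree $n-2$.

**Lemma 3.1.** *A closed $(n+1)$-manifold is graph-like if and only if its structure map lifts to $T$. It is almost framed if and only if its structure map lifts to $B\langle n+1\rangle$.*

*Proof.* The fibration $T\to K$ has a section $s$, and its fibre is $(n-1)$-connected. So on the $(n-1)$-skeleton any map to $T$ is homotopic to its composite with $T\to K\xrightarrow{s}T$. The complement of the dual $1$-skeleton retracts to the $(n-1)$-skeleton. Hence $T$-manifolds are graph-like.

Conversely, a map from a one-dimensional complex to $B$ lifts to $T$, because the fibre is connected. A graph-like manifold therefore has a lift away from a graph. The remaining cells have dimension $n$ and $n+1$, and the corresponding obstruction groups vanish.

The second statement is proved in the same way, using the $n$-skeleton. ∎

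We write $\Omega^{\mathrm{af}}_{n+1}\subset\Omega^{\mathrm{gr}}_{n+1}\subset\Omega^B_{n+1}$ for the subgroups represented by almost framed and by graph-like manifolds.

### 3.2 Results from surgery theory

We use the following classical results. Here $\Theta_n$ is the group of homotopy $n$-spheres.

**(S1)** Let $Y$ be a connected space of finite type over $BO$. Interior surgeries on a $Y$-manifold of dimension $m\ge4$ make its structure map $\lfloor m/2\rfloor$-connected [Kre99].

**(S2)** Let $P$ be a stably framed manifold of dimension $m\ge5$ bounded by a homotopy sphere. Framed surgery makes $P$ contractible if $m$ is odd. It does so for $m\equiv0\bmod4$ if the signature vanishes, and for $m\equiv2\bmod 4$ if the Kervaire invariant vanishes [KM63].

**(S3)** A contractible manifold of dimension at least $6$ with simply connected boundary is a disk. So is a contractible $5$-manifold with boundary $S^4$ [Mil65, Section 9].

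**(S4)** For $n\equiv1\bmod 8$ with $n\ge9$, the Kervaire sphere is non-trivial and generates a direct summand $\mathbb Z_2$ of $\Theta_n$ [BP66, Bru69]. Hence a framed $(n+1)$-manifold whose boundary lies in $2\Theta_n$ has Kervaire invariant zero.

**(S5)** Let $q\ge4$ be even. Consider an oriented stably parallelisable $2q$-manifold which is homotopy equivalent to a wedge of $q$-spheres and has simply connected boundary. Its intersection form is even and determines it up to oriented diffeomorphism [Sma62, Wal62].

In the dimensions not covered by (S4), the next lemma replaces the Kervaire invariant.

**Lemma 3.2.** *Let $n\equiv5\bmod8$. Let $J$ be a finite graph, possibly a point, with a map $s\colon J\to B$. Let $p\colon W\to J$ be a map from a closed $(n+1)$-manifold such that $TW$ and $p^*s^*\xi$ are stably isomorphic over the $(n-1)$-skeleton. Then $W$ admits a $B$-structure with structure map $s\circ p$, and this structure is null-bordant.*

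*Proof.* The structure exists because $\pi_nBO=\pi_{n+1}BO=0$. Its bordism class lies in the image of
$$\pi_{n+1}MJ\longrightarrow\pi_{n+1}(M\mathrm{Spin}\wedge MJ)\longrightarrow\pi_{n+1}MB.$$
The spectrum $MJ$ has cells in degrees $0$ and $1$. After inverting $2$, spin bordism is concentrated in degrees divisible by $4$. So the middle group is a finite $2$-group.

At the prime $2$ the unit of $M\mathrm{Spin}$ factors through a summand $ko$ [ABP67]. Since $\pi_nko=\pi_{n+1}ko=0$, the first map vanishes. ∎

## 4 Obstructions from reflection positivity

Throughout this section $n\ge4$, and $Z$ is a boundary theory for a character $\alpha$ of arbitrary order. We first evaluate $Z$ on highly connected manifolds and then deduce the obstructions.

### 4.1 Boundaries of even dimension

**Proposition 4.1.** *Let $n=2q$ and let $Z$ be simple. Let $P$ be a $(q-1)$-connected $B$-manifold of dimension $n+1$ with non-empty $(q-1)$-connected boundary. Suppose $Z(E)>0$ for every $D^{q+1}$-bundle $E$ over $S^q$ whose structure map lies in the image of $\pi_qP\to\pi_qB$. Then $Z(P)>0$.*

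*The hypothesis holds if this image is zero.*

*Proof.* After removing a disk, $P$ is a bordism which is $(q-1)$-connected relative to either end. Handle trading [Wal71] gives a decomposition of $P$ with one $0$-handle and otherwise only handles of index $q$ and $q+1$. Write $P=H\cup C$, where $H$ consists of the handles of index at most $q$.

In a $(q-1)$-connected $2q$-manifold, every link of $(q-1)$-spheres is trivial by general position. Attaching a $q$-handle to such a boundary therefore amounts to boundary connected sum with a $D^{q+1}$-bundle over $S^q$. The bordism $C^\dagger$ consists of $q$-handles, so
$$H\cong D^{n+1}\natural E_1\natural\cdots\natural E_a,\qquad P\cup C^\dagger\cong P\,\natural\, E_1'\natural\cdots\natural E_b'$$
for such bundles $E_i$ and $E_j'$. Their structure maps factor through that of $P$. By Lemma 2.4(3) and (4),
$$Z(P)\prod_j\frac{Z(E_j')}{d}=Z(H)=d\prod_i\frac{Z(E_i)}{d}.$$
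Hence $Z(P)>0$.

If the structure map of $E$ is null-homotopic, the bundle is stably trivial and hence trivial. By Remark 2.2, $E\cong(S^q\times D^q)\times I$ with its spin structure. Since $S^q\times D^q$ embeds in $\partial D^{n+1}$, Lemma 2.4(2) gives $Z(E)>0$. ∎

### 4.2 Boundaries of odd dimension

**Proposition 4.2.** *Let $n=2q-1$. Let $P$ be a $(q-1)$-connected $(n+1)$-manifold with null-homotopic structure map, bounded by a homotopy sphere. Suppose that $n\equiv3\bmod4$, or that $n\equiv1\bmod8$ and $\partial P\in2\Theta_n$. Then $Z(P)=d$.*

*Proof.* In the second case, (S4), (S2) and (S3) turn $P$ into a disk, and Lemma 2.4(1) applies.

In the first case $q\ge4$ is even. The intersection form of $P$ is even and unimodular, of some rank $g=2r$. By (S3) we may assume $g\ge2$. Let $\Lambda$ be the additive group of even symmetric integral $g\times g$ matrices. For $L\in\Lambda$, let $P_L$ be the manifold of (S5) with intersection matrix $L$, equipped with its spin structure. Put $\phi(L)=Z(P_L)$. By (S5) the function $\phi$ is invariant under $GL_g(\mathbb Z)$.

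*Step 1: $\phi$ is a finite sum of characters.* Let $V=\natural^g(S^{q-1}\times D^q)$. For $L\in\Lambda$, choose a link of $g$ unknotted $(q-1)$-spheres in $S^{2q-1}$ with linking numbers $L_{ij}$. Twist the framing of the $i$-th component by $L_{ii}/2$ times the clutching function of $TS^q$. Joining the tubular neighbourhoods by a tree embeds $V$ in $\partial D^{2q}$. This makes the disk into a morphism $Q_L\colon\emptyset\to V$.

The manifold $Q_{L'}^\dagger\circ Q_L$ is a union of two disks along $V$. It is homotopy equivalent to a wedge of $g$ spheres of dimension $q$, and its boundary is simply connected. It is stably parallelisable because $TS^q$ is stably trivial. Its intersection matrix is $L-L'$. By (S5),
$$\phi(L-L')=\langle Z(Q_{L'}),Z(Q_L)\rangle .$$
Thus $\phi$ is a positive definite function on $\Lambda$ of rank at most $\dim Z(V)$. It is therefore a finite linear combination of unitary characters.

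*Step 2: $\phi$ is periodic.* The characters which occur are permuted by $GL_g(\mathbb Z)$. So each of them is fixed by a subgroup $\Gamma\subset SL_g(\mathbb Z)$ of finite index. Such a subgroup is Zariski dense in $SL_g$, and $\Lambda\otimes\mathbb Q$ is a non-trivial irreducible representation. Hence the group of coinvariants $\Lambda_\Gamma$ is finite. All the characters therefore have finite order, and $\phi$ factors through $\Lambda/N\Lambda$ for some $N\ge1$.

*Step 3: comparison with a hyperbolic form.* Let $L$ be the form of $P$ and let $L_0$ be the sum of $r$ hyperbolic planes. The signature of $L$ is divisible by $8$, so $\det L=(-1)^r=\det L_0$. Even unimodular forms over the $p$-adic integers are classified by rank and determinant [O'M63, Sections 92–93]. So $L$ and $L_0$ are isometric over the $p$-adic integers for every prime $p$.

Each isometry has determinant $\pm1$. Composing with a reflection of $L_0$ if necessary, we may assume the determinant is $1$. Since $SL_g(\mathbb Z)\to SL_g(\mathbb Z/2N)$ is onto, there is $\gamma\in SL_g(\mathbb Z)$ with $\gamma^{\mathsf T}L\gamma-L_0\in N\Lambda$. It follows that $\phi(L)=\phi(L_0)$.

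Finally, $P_{L_0}$ is the complement of a disk in the null-bordant manifold $\#^r(S^q\times S^q)$. So $\phi(L_0)=d$ by Lemma 2.4(1). ∎

### 4.3 The obstruction theorem

**Theorem 4.3.** *Let $n\ge4$ and let $Z$ be a boundary theory for $\alpha$.*

1. *$\alpha$ is trivial on $\Omega^{\mathrm{af}}_{n+1}$.*
2. *If $Z$ is simple, then $\alpha$ is trivial on $\Omega^{\mathrm{gr}}_{n+1}$.*

*Proof.* Define $q$ by $n=2q$ or $n=2q-1$.

(1) Let $W$ be almost framed. We may assume it is connected. The complement $P$ of a disk has null-homotopic structure map, and Lemma 2.4(1) gives
$$Z(P)=\alpha(W)\,d. \tag{4.1}$$
Framed surgery in the interior of $P$ changes neither side.

For even $n$ we can turn $P$ into a disk by (S2) and (S3). For odd $n$ we make $P$ $(q-1)$-connected. Proposition 4.2 then applies unless $n\equiv5\bmod8$.

In the remaining case, Lemma 3.2 with $J$ a point gives a second $B$-structure on $W$ which is null-bordant. By Remark 2.2, its restriction to $P$ is the original structure or its reverse. Applying (4.1) to the second structure gives $Z(P)=d$. Hence $\alpha(W)=1$ in all cases.

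(2) Choose $K$ with $m\ge1$ circles. Lift a graph-like manifold $W$ to $T$ by Lemma 3.1. Make the composite $p\colon W\to K$ transverse to one point in each circle, and let $N_1,\dots,N_m$ be the preimages. Then
$$W=W_0\cup\bigsqcup_i(N_i\times I).$$
Each piece maps to a contractible subset of $K$. So $W_0$ and the $N_i$ are $\widetilde T$-manifolds.

*Step 1: simplifying the $N_i$.* Let $C$ be a $\widetilde T$-bordism from $N_i$ to $N_i'$. Inserting $C^\dagger\circ C$ along $N_i$ preserves the $T$-bordism class of $W$ and allows us to replace $N_i$ by $N_i'$.

For even $n$, (S1) lets us assume that each $N_i$ is non-empty and $(q-1)$-connected. For odd $n$, first make $N_i$ non-empty and connected. The complement of a disk in $N_i$ has the homotopy type of an $(n-1)$-complex, so its map to $\widetilde T$ is null-homotopic. By (S2) we may then assume that $N_i$ is a homotopy sphere.

*Step 2: simplifying $W_0$.* By (S1) we may assume that $W_0$ is $(q-1)$-connected. Let $P$ be obtained from $W_0$ by removing $2m-1$ arcs which join its boundary components. Then $P$ is still $(q-1)$-connected, and $\partial P$ is the connected sum of the components of $\partial W_0$. Lemma 2.4(1) and (4) give
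$$d^{2m-1}Z(P)=Z(W_0)=\alpha(W)\prod_iZ(N_i\times I). \tag{4.2}$$
Every factor $Z(N_i\times I)$ is non-negative. It therefore suffices to show that $Z(P)>0$.

*Step 3: positivity.* The structure map of $P$ factors through $\widetilde T$, so it is zero on $\pi_q$. For even $n$ we conclude by Proposition 4.1.

For odd $n$, $P$ is homotopy equivalent to a wedge of $q$-spheres, so its structure map is null-homotopic. Each $N_i$ occurs twice in $\partial W_0$, with equal or opposite orientations. Hence $\partial P\in2\Theta_n$, and Proposition 4.2 applies unless $n\equiv5\bmod8$.

In the remaining case, apply Lemma 3.2 to $p\colon W\to K$ and a section of $T\to K$. This gives a second $T$-structure on $W$ with the same map $p$, whose class in $\Omega^B_{n+1}$ is zero. Equation (4.2) holds for this structure as well. Removing an arc from $N_i\times I$ leaves a disk by (S3), so $Z(N_i\times I)=d^2$. Thus $Z(P)>0$ for the second structure. By Remark 2.2 the same is true for the original one. ∎

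## 5 Construction of boundary theories

We now construct boundary theories by summing over gauge fields on the boundary. Together with the previous section and the appendix, this proves the main theorem.

### 5.1 Finite gauge theories

For a locally constant function $h$ on a $\pi$-finite space $A$, put
$$\int_Ah=\sum_{a\in\pi_0A}h(a)\prod_{k\ge1}|\pi_k(A,a)|^{(-1)^k},\qquad |A|=\int_A1.$$
The long exact sequence of homotopy groups gives a Fubini formula. For a map $A\to A'$ of $\pi$-finite spaces, one may integrate first over the homotopy fibres and then over $A'$.

**Proposition 5.1.** *Let $B'\to B$ be a fibration with non-empty $\pi$-finite fibre $F$. Suppose $\alpha$ is trivial on the image of $\Omega^{B'}_{n+1}$.*

1. *If the homotopy groups of $F$ vanish above degree $n-1$, then $\alpha$ has a boundary theory.*
2. *If moreover $F$ is connected and $\pi_{n-1}F=0$, then this theory is simple.*

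We call the theories constructed in the proof *finite gauge theories*.

*Proof.* For a manifold $Y$ with a map to $B$, let $\mathcal L(Y)$ be the space of lifts to $B'$. It is $\pi$-finite. A $B$-manifold $W$ together with $\varphi\in\mathcal L(\partial W)$ defines a class in the relative bordism group $\Omega_{n+1}(B,B')$. The sequence
$$\Omega^{B'}_{n+1}\longrightarrow\Omega^B_{n+1}\longrightarrow\Omega_{n+1}(B,B')$$
is exact and $U(1)$ is injective. So $\alpha$ extends to a character $\beta$ of the relative group. Define
$$z(W)=\int_{\varphi\in\mathcal L(\partial W)}\beta(W,\varphi). \tag{5.1}$$
This function is multiplicative and equals $\alpha$ on closed manifolds.

To check positivity, fix an object $V$ and a lift $y\in\mathcal L(\partial V)$. Consider pairs $x=(W,\varphi)$, where $W\colon\emptyset\to V$ and $\varphi$ is a lift on $\partial_fW$ extending $y$. Put
$$k_y(x,x')=\beta(W^\dagger\circ W',\varphi\cup\varphi').$$
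Attaching $W'\times I$, with the product lift on $\partial_fW'\times I$, gives a relative bordism. It shows that
$$k_y(x,x')\,k_y(x',x'')=k_y(x,x'').$$
Since $k_y$ takes values in $U(1)$, it has the form $k_y(x,x')=\overline{u_y(x)}\,u_y(x')$.

Let $\psi_W(y)$ be the integral of $u_y(W,\varphi)$ over all lifts $\varphi$ extending $y$. The Fubini formula for the restriction to $\partial V$ gives
$$z(W^\dagger\circ W')=\int_{y\in\mathcal L(\partial V)}\overline{\psi_W(y)}\,\psi_{W'}(y).$$
This kernel is positive semidefinite of rank at most $|\pi_0\mathcal L(\partial V)|$. Lemma 2.5 therefore provides a functor $Z$.

For closed $V$, the manifolds $r^\dagger\circ r$ and $e\circ e^\dagger$ are closed doubles. So $z$ equals $1$ on both, and $\dim Z(V)=1$.

Under the hypothesis of (1), restriction $\mathcal L(D^{n+1})\to\mathcal L(S^n)$ is an equivalence. A pair $(W,\varphi)$ for which $\varphi$ extends over $W$ is zero in relative bordism. Hence $z(D^{n+1})=|F|>0$, and $Z(D^n)\ne0$.

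For (2), take $V=D^n$. Both manifolds in Lemma 2.5 are then $D^n\times S^1$ with null-homotopic structure map. The relative cells of $(D^n\times S^1,S^{n-1}\times S^1)$ have dimension at least $n$. So restriction of lifts is again an equivalence, and
$$z(D^n\times S^1)=|\mathrm{Map}(S^1,F)|=|F|\,|\Omega F|=1.$$
Hence $\dim Z(D^n)=1$. ∎

### 5.2 The classification

**Theorem 5.2.** *Let $n\ge4$ and let $\alpha$ be a character of $\Omega^B_{n+1}$ of finite order.*

1. *$\alpha$ has a boundary theory if and only if it is trivial on $\Omega^{\mathrm{af}}_{n+1}$.*
2. *$\alpha$ has a simple boundary theory if and only if it is trivial on $\Omega^{\mathrm{gr}}_{n+1}$.*

*In both cases the boundary theory can be chosen to be a finite gauge theory. The existence statements also hold for $n=3$.*

*Proof.* The conditions are necessary by Theorem 4.3.

Suppose $\alpha$ is trivial on $\Omega^{\mathrm{gr}}_{n+1}$. By Lemma 3.1 it is trivial on $\Omega^T_{n+1}$. Propositions A.3 and A.4 give a fibration $B'\to B$ such that $\alpha$ is trivial on $\Omega^{B'}_{n+1}$. Its fibre is connected and $\pi$-finite, with no homotopy above degree $n-2$. Now apply Proposition 5.1(2).

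For the first statement, use $B\langle n+1\rangle$ in place of $T$ and apply Proposition 5.1(1). ∎

**Corollary 5.3.** *An anomaly in dimension $n\ge4$ is matched by a boundary theory if and only if it is trivial on the torsion elements of $\Omega^{\mathrm{af}}_{n+1}$. It is matched by a simple boundary theory if and only if it is trivial on the torsion elements of $\Omega^{\mathrm{gr}}_{n+1}$.*

*Proof.* Necessity follows from Theorem 4.3. Conversely, let $S$ be either subgroup. An anomaly trivial on the torsion of $S$ defines a character of the image of $\mathrm{Tors}\,\Omega^B_{n+1}$ in $\Omega^B_{n+1}/S$. It extends to a homomorphism $\Omega^B_{n+1}/S\to\mathbb Q/\mathbb Z$. This has finite order because the group is finitely generated, so Theorem 5.2 applies. ∎

### 5.3 Unbroken one-form symmetries

Let $n=4$. The fluxes of a one-form symmetry through a $2$-sphere are elements of $\pi_2B$. Fix a $\pi$-submodule $U\subset\pi_2B$.

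We say that a simple boundary theory *preserves* $U$ if $Z(E)\ne0$ for every $D^3$-bundle $E$ over $S^2$ whose structure map lies in $U$. For the trivial bundle this says that the partition function on $S^2\times S^2$ with flux is non-zero. That is the consequence of an unbroken symmetry used in [CO19].

**Theorem 5.4.** *A character $\alpha$ of $\Omega_5^B$ of finite order has a simple boundary theory preserving $U$ if and only if $\alpha(W)=1$ for every closed connected $W$ such that*

- *$\pi_1W$ is free, and*
- *the image of $\pi_2W\to\pi_2B$ lies in $U$.*

*The theory can be chosen to be a gauge theory for an ordinary finite group, with $Z(E)$ independent of the flux in $U$.*

*Proof.* As in Section 3.1, let $T_U\to T_1$ be the fibration classified by an extension to $T_1$ of the class $\pi_2B\to\pi_2B/U$. It fibres over $K$. The fibre is simply connected and has second homotopy group $U$.

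A manifold $W$ as in the statement lifts to $T_1$, because $\pi_1W$ is free. It lifts further to $T_U$, because a free group has no cohomology in degree two, so the obstruction is detected on $\pi_2W$. Conversely, by (S1) every $T_U$-manifold is bordant to such a $W$. So the condition says that $\alpha$ is trivial on $\Omega_5^{T_U}$.

Suppose $Z$ preserves $U$. Every $D^3$-bundle over $S^2$ is the product of a $D^2$-bundle with $I$. Hence $Z(E)>0$ for all fluxes in $U$, by Lemma 2.4(2). Now repeat the proof of Theorem 4.3(2) with $T_U$ in place of $T$. Steps 1 and 2 only use that the fibre is simply connected. In Step 3 the image of $\pi_2P$ lies in $U$, so Proposition 4.1 applies.

For the converse, Propositions A.3 and A.4 give $T_U\to B'\to B$ with $\alpha$ trivial on $\Omega_5^{B'}$. The fibre of $B'\to B$ is $B\Gamma$ for a finite group $\Gamma$. A bundle $E$ with flux in $U$ lifts to $T_U$, and hence to $B'$. Since $E$ and $\partial E$ are simply connected, $\mathcal L(E)\simeq\mathcal L(\partial E)\simeq B\Gamma$. So (5.1) gives $Z(E)=1/|\Gamma|$. ∎

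## 6 Examples and computations

In this section we find generators for the two groups of test manifolds. Except in Section 6.3 we assume $n\ge4$.

Let $M^{4k}$ be the Milnor–Kervaire manifold. It is a closed $(2k-1)$-connected almost parallelisable manifold of minimal positive signature [MK60], and we give it its spin structure. Up to orientation we may take $M^4=K3$.

### 6.1 Homotopy spheres and connected groups

**Proposition 6.1.** *The group $\Omega^{\mathrm{af}}_{n+1}$ is generated by homotopy spheres with arbitrary $B$-structures, together with $M^{n+1}$ if $4$ divides $n+1$.*

*Proof.* Write a connected almost framed manifold as $W=P\cup D^{n+1}$. By framed surgery we may assume that $P$ is simply connected.

If $n\equiv5\bmod8$, Lemma 3.2 and Remark 2.2 give a null-bordant structure on $W$ which agrees with the given one on $P$. The difference of the two classes is represented by a union of two disks.

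If $4$ divides $n+1$, subtract a multiple of $M^{n+1}$ to make the signature zero. If $n\equiv1\bmod8$, the Kervaire invariant vanishes by (S4). In these cases, and for even $n$, (S2) turns $W$ into a homotopy sphere. ∎

**Corollary 6.2.** *Suppose $\pi=1$, as is the case when $G_b$ is connected. An anomaly is matched by a simple boundary theory if and only if it is trivial on all homotopy spheres with $B$-structure which have finite order in $\Omega^B_{n+1}$. Otherwise it is not matched by any boundary theory.*

*Proof.* Take $K$ to be a point, so that $T=B\langle n\rangle$. Surgery makes a closed $T$-manifold simply connected. The complement of a disk then has no cohomology above degree $n-1$, so its map to $T$ is null-homotopic. Hence $\Omega^{\mathrm{gr}}_{n+1}=\Omega^{\mathrm{af}}_{n+1}$.

All $B$-manifolds are oriented, and torsion classes have signature zero. Now apply Proposition 6.1 and Corollary 5.3. ∎

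**Example 6.3.** Let $n=8$ and $G=Sp(N)\times\mathbb Z_2^c$ with $N\ge2$. Let $\alpha$ be given by the mod $2$ index of the Dirac operator twisted by the adjoint bundle minus its rank. This is the gauge anomaly of an adjoint fermion, which [GHOTY17] proposed to cancel by a topological field theory. Since $\pi_8Sp(N)=0$, every $Sp(N)$-bundle on a homotopy $9$-sphere is trivial. By Corollary 6.2 such a theory exists, and it can be taken reflection positive with a unique vacuum.

**Example 6.4.** A massive Majorana fermion defines a character of $\Omega^{\mathrm{Pin}^+}_{8k+4}$ with value $(-1)^{\hat A/2}$ on spin manifolds. The $\hat A$-genus of $M^{8k+4}$ is twice an odd number. For $k\ge1$ this character therefore has no boundary theory, by Theorem 4.3(1). The argument does not apply for $k=0$, because (S5) fails in dimension four.

### 6.2 Finite groups

For $k\equiv1,2\bmod8$ with $k\ge9$, let $\Sigma^k$ be a homotopy sphere which does not bound a spin manifold. Its spin bordism class is unique. In all other dimensions $k\ge3$, homotopy spheres are spin boundaries [ABP67].

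**Corollary 6.5.** *Let $G$ be finite and without time reversal. An anomaly is matched by a simple boundary theory if and only if it is trivial on the following manifolds, where the circle carries an arbitrary $B$-structure.*

| $n \bmod 8$ | test manifolds |
|---|---|
| $0$ | $S^1\times M^n$ and $\Sigma^{n+1}$ |
| $1$ | $S^1\times\Sigma^n$ and $\Sigma^{n+1}$ |
| $2$ | $S^1\times\Sigma^n$ |
| $4$ | $S^1\times M^n$ |
| $3,5,6,7$ | none |

*If $G$ is bosonic, only the manifolds $S^1\times M^n$ have to be tested.*

*Proof.* For any finite $G$ we have $B\langle n\rangle=BO\langle n\rangle$. The action of $B\mathrm{Spin}$ and a section of $T\to K$ give a map $BO\langle n\rangle\times K\to T_1$. By obstruction theory it lifts to $T$, and the lift is an equivalence on the fibres over $K$. Hence
$$MT\simeq MO\langle n\rangle\wedge MK. \tag{6.1}$$

Without time reversal, $MK$ is the suspension spectrum of $K_+$. So $\Omega^{\mathrm{gr}}_{n+1}$ is generated by $O\langle n\rangle$-manifolds of dimension $n+1$, and by products of circles with $O\langle n\rangle$-manifolds of dimension $n$. The $n$-dimensional ones are almost framed. The $(n+1)$-dimensional ones are bordant to almost framed manifolds, as in Corollary 6.2.

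Now apply Proposition 6.1 to spin bordism, using $\Omega_4^{\mathrm{Spin}}=\mathbb Z\cdot K3$ in dimension four. For $n\equiv3\bmod4$ the resulting group is generated by $M^{n+1}$ and is torsion free. The last statement holds because homotopy spheres are oriented boundaries. ∎

In dimension four we recover the completeness of the $K3$ obstruction of [CO20] for finite groups; compare [CWY24, DY25, DYY25]. Time reversal may be included.

**Corollary 6.6.** *Let $n=4$ and let $G$ be any finite fermionic group. An anomaly is matched by a simple boundary theory if and only if it is trivial on $S^1\times K3$ for every $B$-structure on the circle.*

*Proof.* By Corollary 6.5 we may assume that the even subgroup $\Phi_0\subset\Phi$ has index two. By (6.1) and $\Omega_5^{\mathrm{Spin}}=0$, we have $\Omega_5^T\cong H_1(\Phi;\mathbb Z^\theta)$, where the coefficients are generated by $K3$.

The sequence $0\to\mathbb Z\to\mathbb Z[\Phi/\Phi_0]\to\mathbb Z^\theta\to0$ shows that $H_1(\Phi_0;\mathbb Z)\to H_1(\Phi;\mathbb Z^\theta)$ is onto. So $\Omega_5^T$ is generated by the products $S^1\times K3$. ∎

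### 6.3 Dimension three

**Proposition 6.7.** *Let $n=3$ and let $G$ be a compact fermionic group. An anomaly which is matched by a boundary theory is trivial on all $4$-spheres of finite order in $\Omega^B_4$.*

*Conversely, an anomaly with this property is matched by a simple boundary theory in each of the following cases:*

- *$G$ has no time reversal;*
- *$G$ is bosonic;*
- *$G$ has time reversal and the anomaly is trivial on $K3$.*

*Proof.* A sphere is a union of two disks, so the first claim follows from Lemma 2.4(1) and (2).

Since $\pi_2$ of a Lie group vanishes, $\widetilde T$ is $3$-connected. Every $3$-dimensional $\widetilde T$-manifold therefore comes from a spin manifold and is null-bordant. Cutting as in the proof of Theorem 4.3 shows that $\Omega_4^{\mathrm{gr}}$ is generated by $\widetilde T$-manifolds.

The structure of a connected $4$-dimensional $\widetilde T$-manifold agrees with the one induced by its spin structure outside a disk. So $\Omega_4^{\mathrm{gr}}$ is generated by $K3$ and by $4$-spheres.

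Without time reversal, the signature shows that every torsion element of this group is represented by a sphere. With time reversal, $K3$ has order at most two. If $G$ is also bosonic, then $2[\mathbb{CP}^2]=0$ and hence $[K3]=-16[\mathbb{CP}^2]=0$. In each of the listed cases the anomaly is trivial on the torsion of $\Omega^{\mathrm{gr}}_4$. We conclude as in Corollary 5.3, using the existence part of Theorem 5.2. ∎

## Appendix A. Finite approximations of tangential structures

This appendix supplies the homotopy theory used in Section 5. The method is a fibrewise form of profinite completion [AM69]. We need two standard facts.

- Free groups are good [Ser97, I.2.6]. That is, for a finite $\Phi$-module $M$, the cohomology $H^*(\Phi;M)$ is the colimit of the cohomology of the finite quotients of $\Phi$ acting on $M$.
- For a finitely generated abelian group $A$, a finite abelian group $M$ and $k\ge1$,
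$$\operatorname{colim}_jH^*(K(A/j!A,k);M)\cong H^*(K(A,k);M). \tag{A.1}$$

For $k=1$, (A.1) follows from the cases where $A$ is finite or $A=\mathbb Z$. For larger $k$ it follows inductively from the bar spectral sequence.

**Definition A.1.** Let $Y$ be a space of finite type over $B$. A *finite approximation of height $h$* to $Y$ is a tower $\cdots\to Y_2\to Y_1$ over $B$, with compatible maps from $Y$, such that:

- each $Y_j\to B$ has $\pi$-finite fibre with no homotopy above degree $h$;
- $\operatorname{colim}_jH^*(Y_j;M)\to H^*(Y;M)$ is an isomorphism for every finite $\pi$-module $M$.

We call it *connected* if the fibres are connected.

**Lemma A.2.** *Let $A$ be a finitely generated $\pi$-module and let $2\le k\le h+1$. Let $Y'\to Y$ be the fibration with fibre $K(A,k-1)$ classified by $x\in H^k(Y;A)$. If $Y$ has a finite approximation of height $h$, then so does $Y'$. The same holds for connected approximations.*

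*Proof.* Put $A_j=A/j!A$. After passing to a subtower, we choose classifying maps $x_j$ for classes in $H^k(Y_j;A_j)$ which are compatible with each other and with $x$.

Suppose $x_j$ has been chosen, together with a homotopy on $Y$ to the reduction of $x$. The reduction of $x$ to $A_{j+1}$ comes from a later stage of the tower, and this defines $x_{j+1}$. The reduction of $x_{j+1}$ and the pullback of $x_j$ are equipped with a homotopy on $Y$. The obstruction to extending it lies in $H^k(Y_{j+1},Y;A_j)$. These relative groups have colimit zero, so the obstruction vanishes further along the tower.

Let $Y_j'\to Y_j$ be classified by $x_j$. Its fibre is $K(A_j,k-1)$, so the conditions on the fibres over $B$ hold. The colimit of the $E_2$-terms of the Serre spectral sequences is
$$\operatorname{colim}_i\operatorname{colim}_jH^a\big(Y_j;H^b(K(A_i,k-1);M)\big).$$
The coefficients are finite $\pi$-modules, so the inner colimit replaces $Y_j$ by $Y$. Since $Y$ has finite type, (A.1) identifies the result with $H^a(Y;H^b(K(A,k-1);M))$. This is the $E_2$-term for $Y'\to Y$, which proves the claim. ∎

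**Proposition A.3.** *The space $T$ has a connected finite approximation of height $n-2$, and $T_U$ has one of height $1$. The space $B\langle n+1\rangle$ has a finite approximation of height $n-1$.*

*Proof.* Let $R$ be the kernel of $\Phi\to\pi$. Choose a decreasing cofinal sequence $R_j\subset R$ of finite index normal subgroups of $\Phi$, and put
$$Y_j=B\times_{B\pi}B(\Phi/R_j).$$
The fibre of $Y_j\to B$ is $B(R/R_j)$.

The spaces $Y_j$ and $T_1$ fibre over $B(\Phi/R_j)$ and $K$ respectively, both with fibre the universal cover of $B$. The cohomology groups of this fibre with coefficients in $M$ are finite $\pi$-modules. Goodness of $\Phi$ and the Serre spectral sequence show that the $Y_j$ form a connected approximation of height $1$ to $T_1$. Applying Lemma A.2 for $k=2,\dots,n-1$ gives the claim for $T$. Applying it for $k=2$ gives the claim for $T_U$.

For $B\langle n+1\rangle$, start from the universal cover of $B$. It is a finite cover and so approximates itself. Then apply Lemma A.2 to the Whitehead tower for $k=2,\dots,n$. ∎

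**Proposition A.4.** *Let $(Y_j)$ be a finite approximation to $Y$. Let $\alpha$ be a character of $\Omega^B_{n+1}$ of finite order which is trivial on $\Omega^Y_{n+1}$. Then $\alpha$ is trivial on $\Omega^{Y_j}_{n+1}$ for some $j$.*

*Proof.* The functor $\mathrm{Hom}(\pi_*(-),\mathbb Q/\mathbb Z)$ is a cohomology theory on spectra. For the Thom spectrum of $Y$, its Atiyah–Hirzebruch spectral sequence is the first quadrant spectral sequence
$$H^a\big(Y;\mathrm{Hom}(\pi_b^s,\mathbb Q/\mathbb Z)\big)\Longrightarrow\mathrm{Hom}(\Omega^Y_{a+b},\mathbb Q/\mathbb Z).$$
The coefficients are twisted by $w_1(\xi)$. They are unions of finite $\pi$-modules, and all spaces involved have finite type. So the $E_2$-term for $Y$ is the colimit of the $E_2$-terms for the $Y_j$. It follows that
$$\operatorname{colim}_j\mathrm{Hom}(\Omega^{Y_j}_{n+1},\mathbb Q/\mathbb Z)\cong\mathrm{Hom}(\Omega^Y_{n+1},\mathbb Q/\mathbb Z).$$
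The character $\alpha$ defines an element of the left side which maps to zero. It therefore vanishes at a finite stage. ∎

## References

[ABP67] D. W. Anderson, E. H. Brown and F. P. Peterson. The structure of the Spin cobordism ring. *Ann. of Math.* 86:271–298, 1967.

[AM69] M. Artin and B. Mazur. *Etale homotopy*. Lecture Notes in Math. 100, Springer, 1969.

[BHMV95] C. Blanchet, N. Habegger, G. Masbaum and P. Vogel. Topological quantum field theories derived from the Kauffman bracket. *Topology* 34:883–927, 1995.

[B​P66] E. H. Brown and F. P. Peterson. The Kervaire invariant of $(8k+2)$-manifolds. *Amer. J. Math.* 88:815–826, 1966.

[Bru69] G. Brumfiel. On the homotopy groups of BPL and PL/O. II. *Topology* 8:305–311, 1969.

[CO19] C. Córdova and K. Ohmori. Anomaly obstructions to symmetry preserving gapped phases. arXiv:1910.04962.

[CO20] C. Córdova and K. Ohmori. Anomaly constraints on gapped phases with discrete chiral symmetry. *Phys. Rev. D* 102:025011, 2020.

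[CWY24] M. Cheng, J. Wang and X. Yang. (3+1)d boundary topological order of (4+1)d fermionic SPT state. Preprint, 2024.

[DR89] S. Doplicher and J. E. Roberts. A new duality theory for compact groups. *Invent. Math.* 98:157–218, 1989.

[DY25] T. Décoppet and M. Yu. The classification of 3+1d symmetry enriched topological order. Preprint, 2025.

[DYY25] A. Debray, W. Ye and M. Yu. How to build anomalous (3+1)d topological quantum field theories. Preprint, 2025.

[FCV13] L. Fidkowski, X. Chen and A. Vishwanath. Non-abelian topological order on the surface of a 3D topological superconductor from an exactly solved model. *Phys. Rev. X* 3:041016, 2013.

[FH21] D. S. Freed and M. J. Hopkins. Reflection positivity and invertible topological phases. *Geom. Topol.* 25:1165–1330, 2021.

[FHLT10] D. S. Freed, M. J. Hopkins, J. Lurie and C. Teleman. Topological quantum field theories from compact Lie groups. In *A celebration of the mathematical legacy of Raoul Bott*, AMS, 2010.

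[FKNSWW05] M. Freedman, A. Kitaev, C. Nayak, J. Slingerland, K. Walker and Z. Wang. Universal manifold pairings and positivity. *Geom. Topol.* 9:2303–2317, 2005.

[FT21] D. S. Freed and C. Teleman. Gapped boundary theories in three dimensions. *Comm. Math. Phys.* 388:845–892, 2021.

[GHOTY17] I. García-Etxebarria, H. Hayashi, K. Ohmori, Y. Tachikawa and K. Yonekura. 8d gauge anomalies and the topological Green–Schwarz mechanism. *JHEP* 11:177, 2017.

[GRW26] B. Gripaios and O. Randal-Williams. TQFTs do not detect the Milnor sphere. Preprint, 2026.

[KM63] M. Kervaire and J. Milnor. Groups of homotopy spheres: I. *Ann. of Math.* 77:504–537, 1963.

[KOT19] R. Kobayashi, K. Ohmori and Y. Tachikawa. On gapped boundaries for SPT phases beyond group cohomology. *JHEP* 11:131, 2019.

[Kre99] M. Kreck. Surgery and duality. *Ann. of Math.* 149:707–754, 1999.

[Mil65] J. Milnor. *Lectures on the h-cobordism theorem*. Princeton University Press, 1965.

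[MK60] J. Milnor and M. Kervaire. Bernoulli numbers, homotopy groups, and a theorem of Rohlin. In *Proc. Internat. Congress Math. 1958*, Cambridge University Press, 1960.

[MS23] L. Müller and L. Stehouwer. Reflection structures and spin statistics in low dimensions. arXiv:2301.06664.

[MSz20] L. Müller and R. J. Szabo. 't Hooft anomalies of discrete gauge theories and non-abelian group cohomology. *Comm. Math. Phys.* 375:1581–1627, 2020.

[Müg07] M. Müger. Abstract duality theory for symmetric tensor ∗-categories. Appendix to H. Halvorson, Algebraic quantum field theory. In *Philosophy of Physics*, North-Holland, 2007.

[Mül26] L. Müller. Topological defects in reflection positive topological field theories. arXiv:2608.07217.

[MW26] J. McNamara and Z. Wang. Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories. arXiv:2607.01322.

[O'M63] O. T. O'Meara. *Introduction to quadratic forms*. Springer, 1963.

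[Qui95] F. Quinn. Lectures on axiomatic topological quantum field theory. In *Geometry and quantum field theory*, AMS, 1995.

[RSP22] D. Reutter and C. Schommer-Pries. Semisimple field theories detect stable diffeomorphism. arXiv:2206.10031.

[Ser97] J.-P. Serre. *Galois cohomology*. Springer, 1997.

[Sma62] S. Smale. On the structure of manifolds. *Amer. J. Math.* 84:387–399, 1962.

[Ste24] L. Stehouwer. The spin-statistics theorem for topological quantum field theories. arXiv:2403.02282.

[Tac20] Y. Tachikawa. On gauging finite subgroups. *SciPost Phys.* 8:015, 2020.

[VS13] A. Vishwanath and T. Senthil. Physics of three-dimensional bosonic topological insulators: surface-deconfined criticality and quantized magnetoelectric effect. *Phys. Rev. X* 3:011016, 2013.

[Wal62] C. T. C. Wall. Classification of $(n-1)$-connected $2n$-manifolds. *Ann. of Math.* 75:163–189, 1962.

[Wal71] C. T. C. Wall. Geometrical connectivity I. *J. London Math. Soc.* (2) 3:597–604, 1971.

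[Wes26] G. Wesley. Unitary TQFTs, unitary disk-like $n$-categories, and higher Hilbert spaces. arXiv:2609.19713.

[Wit82] E. Witten. An SU(2) anomaly. *Phys. Lett. B* 117:324–328, 1982.

[Wit85] E. Witten. Global gravitational anomalies. *Comm. Math. Phys.* 100:197–229, 1985.

[WS14] C. Wang and T. Senthil. Interacting fermionic topological insulators/superconductors in three dimensions. *Phys. Rev. B* 89:195124, 2014.

[WWW18] J. Wang, X.-G. Wen and E. Witten. Symmetric gapped interfaces of SPT and SET states: systematic constructions. *Phys. Rev. X* 8:031048, 2018.

[Yon19] K. Yonekura. On the cobordism classification of symmetry protected topological phases. *Comm. Math. Phys.* 368:1121–1173, 2019.
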